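\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[round]{natbib}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator\E{\mathbb{E}}
\DeclareMathOperator\KL{KL}
\DeclareMathOperator\err{err}
\newcommand\T{{\scriptscriptstyle\mathsf{T}}}
\newcommand\truth{\theta^\star}
\newcommand\sphere{S^{d-1}}
\newcommand\calF{\mathcal{F}}
\newcommand\calL{\mathcal{L}}
\newcommand\calP{\mathcal{P}}

\title{On the exact sample complexity of structured\\ logistic regression with normal design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many samples are needed to estimate a logistic regression parameter that lies in a given subset of the unit sphere, when the covariates are standard normal. The answer is a one-dimensional variational formula in which the parameter set enters only through Gaussian mean estimation. It holds for every set, dimension, inverse temperature and target error, and it gives the exact leading constant once the effective dimension exceeds a power of the logarithm of the sample size. The formula extends to every response model with a bounded density, smooth or not. As consequences, we obtain two-sided bounds for arbitrary sets in terms of their Gaussian minimax risk, the exact constant for sparse logistic regression and one-bit compressive sensing, and an analogue of Pinsker's constant for noiseless classification.
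\end{abstract}

\section{Introduction}

We ask how the sample complexity of logistic regression with normal design depends jointly on the \emph{parameter set} $K$, the \emph{inverse temperature} $\beta\in(0,\infty]$, and the \emph{target error} $\epsilon\in(0,1)$. We answer this with the correct leading constant and with no assumption on $K$.

The unknown parameter $\truth$ belongs to a subset $K$ of the unit sphere $\sphere$, where $d\ge2$. The data are $n$ independent pairs $(x_i,y_i)$. The covariate $x_i$ is standard normal in $\mathbb R^d$, and $y_i\in\{-1,1\}$ equals $1$ with conditional probability $f(x_i^\T\truth)$, where $f(z)=1/(1+e^{-\beta z})$. For $\beta=\infty$, the label is the sign of $x_i^\T\truth$. Let $n^\star(K,\beta,\epsilon)$ be the least $n$ for which some estimator $\hat\theta\in\sphere$ has $\|\hat\theta-\truth\|\le\epsilon$ with probability at least $3/4$, for all $\truth\in K$.

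Two functions of an error level $v$ describe the answer. The first depends only on the response model. Write $\err(\theta,w)=1-(\theta^\T w)^2$, and set
\[
 J(v)=I(x;y\mid w^\T x)\qquad\text{for any unit vector $w$ with }\err(\truth,w)=v .
\]
This is the information about the label that is lost by looking in the direction $w$. In the logistic model, $J'(v)\asymp J(v)/v\asymp\min\{\beta^2,\beta,v^{-1/2}\}$.

The second function does not depend on the response model. Draw $\truth$ from a prior $\Pi$, and observe $t$ independent $N(\truth,I_d)$ vectors. Let $\iota_t$ be the logarithm of the posterior density relative to $\Pi$, evaluated at $\truth$. Define the random function
\[
 R(v)=\sup_{t\in\{0,1,2,\dots\}}\{\iota_t-tv/2\}.
\]
Our main result (Theorem~\ref{thm:main}) says that the best error attainable from $n$ labeled samples is
\begin{equation}\label{eq:formula}
 v_n=\arg\min_v\,\{nJ(v)+R(v)\},
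\end{equation}
up to factors $1\pm\delta$ in $n$ and in $J(v_n)$, and an additive $(C\ln(n)/\delta)^{10}$ in $nJ(v_n)$. The quantity $nJ(v_n)$ plays the role of an effective dimension; the ambient dimension does not appear. The minimax error on $K$ is obtained by taking the worst prior on $K$.

We derive three explicit consequences. Put $v=\epsilon^2-\epsilon^4/4$.
\begin{itemize}
\item \emph{Arbitrary sets} (Theorems~\ref{thm:genlower} and~\ref{thm:genupper}). Let $t^\star(K,u)$ be the number of $N(\truth,I_d)$ observations needed to estimate $\truth\in K$ with squared error $u$. With the same kind of slack as above,
\begin{equation}\label{eq:sandwich}
 \sup_{v\le u<1}\frac{u\,t^\star(K,u)}{2J(u)}\ \le\ n^\star(K,\beta,\epsilon)\ \le\ \sup_{v\le u<1}\frac{t^\star(K,u)}{2J'(u)} .
\end{equation}
The two sides are always within an absolute factor. They agree to first order if the suprema are reached where $\beta^2u\to0$.
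\item \emph{Sparse vectors} (Theorems~\ref{thm:sparselower} and~\ref{thm:sparseupper}). For $k$-sparse unit vectors, under the growth conditions \eqref{eq:sparse},
\[
 n^\star=(1+o(1))\,\frac{k\ln(d/k)}{J(v)} .
\]
For $\beta=\infty$ and $\epsilon\to0$ we have $J(v)\sim c_0\epsilon$, with an explicit $c_0\approx0.72$.
\item \emph{Sobolev ellipsoids} (Theorems~\ref{thm:elllower} and~\ref{thm:ellupper}). For $\beta=\infty$ and the constraint $\sum_i i^{2\alpha}\theta_i^2\le Q$, the minimax error is $(1+o(1))\epsilon_n$, where
\begin{equation}\label{eq:pinsker}
 \epsilon_n=\bigl((2\alpha+1)Q\bigr)^{\frac1{2\alpha+2}}\Bigl(\frac{\alpha}{(\alpha+1)c_0n}\Bigr)^{\frac{\alpha}{\alpha+1}} .
\end{equation}
\end{itemize}

\subsection{Motivation}

\citet{hm} showed that for $K=\sphere$ the sample complexity is $d/(\beta^2\epsilon^2)$, $d/(\beta\epsilon^2)$ or $d/\epsilon$, up to logarithmic factors, with changes at $\beta\asymp1$ and $\beta\asymp1/\epsilon$. The case $\beta=\infty$ goes back to \citet{long95,long03}. Since then, \citet{clm} have removed the logarithms for maximum likelihood when $\beta\gtrsim1$ and $n\gtrsim\beta d$. \citet{mm} have treated sparse vectors, up to logarithms, with an efficient algorithm, and \citet{cm} have found the minimax rate for estimating $\beta$ itself.

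These results concern two particular parameter sets, and they leave the constants open. In one-bit sensing and in kernel classification, the structure of the parameter is what makes estimation possible. \citet{pvy} handle general sets by reducing to Gaussian mean estimation, but their bounds stop improving once $\beta$ exceeds a constant. Our results give the exact rate of exchange between labeled samples and Gaussian observations. In particular, the three regimes of Hsu and Mazumdar are the three regimes of $J'$, and by \eqref{eq:sandwich} this one function governs every parameter set.

At zero temperature $J(u)\sim2uJ'(u)$, so the two sides of \eqref{eq:sandwich} differ by a factor of two at small errors. Ellipsoids attain the right side. Sparse vectors, which have the familiar $t^\star\approx2k\ln(d/k)/u$, attain the left side. Formula \eqref{eq:formula} decides where in this range a given problem falls.

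\subsection{Techniques}

\paragraph{From prediction to estimation.}
Knowing a direction with error $v$ allows one to predict labels with excess logarithmic loss $J(v)$. Our main new tool is a converse (Lemma~\ref{lem:list}). From \emph{any} predictor with excess loss $J(v)$, one can extract a short list of directions, one of which has error about $v$. This loses no constant factor, however small $J(v)$ is. The proof combines Gaussian hypercontractivity with an energy increment argument.

\paragraph{Lower and upper bounds.}
We give a Bayesian $j$ labeled samples together with $t$ Gaussian observations. The information gained is a cumulative prediction loss, an identity used for minimax rates by \citet{ho} and \citet{yb}. Our lists show that, on a typical sample path, it grows at rate $J(V)$ in $j$ and at rate $V/2$ in $t$, for one and the same number $V$. This is an approximate Hamilton--Jacobi equation, and solving it gives both the lower and the upper bound. The use of such equations in inference is due to \citet{mourrat}. Our derivation needs no concentration of overlaps or of the free energy, and both can fail for a general prior.

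\subsection{Other related works}

\paragraph{Replica formulas.}
With $\iota_t$ replaced by its mean, \eqref{eq:formula} is the replica-symmetric formula of statistical physics; see \citet{oh} for the perceptron. \citet{bkmmz} proved it for priors with i.i.d.\ coordinates, a fixed response model, and $n/d$ tending to a constant. There are extensions to sublinear sparsity \citep{lbm} and to multilayer priors \citep{cx}. These theorems compute a mutual information to within $o(n)$. That accuracy does not determine the sample complexity when $J(v)\to0$, as happens whenever $\epsilon\to0$ or $\beta\to0$.

\paragraph{Structured parameters.}
\citet{sc} give sharp thresholds for support recovery from one-bit measurements. \citet{mwl} bound the number of one-bit measurements for general priors in terms of covering numbers. \citet{clkz} derive learning exponents for particular kernel classifiers under Gaussian design. For Gaussian mean estimation, \citet{pinsker} found the exact constant on ellipsoids, and \citet{neykov} found the rate on every bounded convex set.

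\subsection{Notations}

The letters $C,c$ denote positive absolute constants that may change between uses. Estimators may be randomized. We write $\Phi$ for the standard normal distribution function and $h$ for the binary entropy in nats, and we set $c_0=(2\pi)^{-1/2}\int h(\Phi(z))\,dz$. Formally, $t^\star(K,u)$ is the least $t\ge0$ for which some $\mathbb R^d$-valued estimator based on $t$ independent $N(\truth,I_d)$ vectors has squared error at most $u$ with probability at least $1/2$, for all $\truth\in K$.

\section{A formula for the optimal error}\label{sec:main}

We work with a general response model. Given $x$, the response has density $p(y\mid x^\T\truth)$ with respect to a probability measure $\nu$, and $p\le M$ for some $M\ge2$. Every binary response qualifies, with $\nu$ uniform and $M=2$. We assume $J(1)>0$, and put $J(v)=J(1)$ for $v>1$. By Lemma~\ref{lem:J}, $J$ is continuous, nondecreasing and concave, with $J(0)=0$ and $J\le\ln M$. We write $J'$ for its right derivative.

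Given $n\ge3$ and $\delta\in(0,1/2)$, choose $\sigma\in(0,n^{-2}]$ with $J(\sigma)\le n^{-2}$, and set
\[
 A=\ln(M/\sigma),\qquad L=(CA/\delta)^{10},
\]
where $C$ is sufficiently large. In the logistic model one can take $A\le C\ln n$ for all $\beta$ (Lemma~\ref{lem:logistic}).

Let $\truth\sim\Pi$. Given $\truth$, generate the labeled samples and the Gaussian observations independently. The estimators in this section see only the labeled samples. For $s\ge0$, let
\[
 F(s)=\min_{0\le v\le2}\{sJ(v)+R(v)\},
\]
and let $v_s$ be the smallest minimizer. It exists almost surely, since $R$ is lower semicontinuous and $R(2)<\infty$ by Lemma~\ref{lem:gausslist} with the list $\{0\}$.

\begin{theorem}\label{thm:main}
Let $\Pi$ be any prior on $\sphere$, and suppose $n\ge L$.
\begin{enumerate}
\item[(a)] Some estimator based on $n$ samples satisfies, with probability at least $1-1/n$,
\[
 J(\err(\truth,\hat\theta))\le(1+\delta)J(v_{(1-\delta)n})+L/n .
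\]
\item[(b)] Every estimator based on $n$ samples satisfies, with probability at least $1-1/n$,
\[
 J(\err(\truth,\hat\theta))\ge(1-\delta)J(v_{(1+\delta)n})-L/n .
\]
\end{enumerate}
If $y$ is binary and $\Pr(y=1\mid x)$ is nondecreasing in $x^\T\truth$, then $\err$ may be replaced by $\err_+(\theta,w)=1-\max\{\theta^\T w,0\}^2$.
\end{theorem}

For $\epsilon\in(0,1)$, the event $\|\hat\theta-\truth\|\le\epsilon$ is the event $\err_+\le\epsilon^2-\epsilon^4/4$.

To pass from priors to sets we use the minimax theorem \citep[Chapter~2]{lecam}, in the following form. Consider a dominated experiment with a compact action space and a closed set of successful actions for each parameter. Then the best worst-case success probability is attained, and it equals the infimum of the Bayes success probability over finitely supported priors. Thus the best worst-case probability $S_K(r)$ of achieving $J(\err)\le r$ on $K$ satisfies
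\begin{align*}
 S_K(r)&\ge\inf_\Pi\Pr\bigl[(1+\delta)J(v_{(1-\delta)n})+L/n\le r\bigr]-1/n,\\
 S_K(r)&\le\inf_\Pi\Pr\bigl[(1-\delta)J(v_{(1+\delta)n})-L/n\le r\bigr]+1/n,
\end{align*}
where $\Pi$ ranges over priors on $K$. This is the minimax form of \eqref{eq:formula}.

The proof uses the parameters
\[
 \eta=c\delta^2/A,\qquad\gamma=e^{8\eta},\qquad\Lambda=CA^2/\eta^2,\qquad T=\lceil e^{4A}\rceil,
\]
with $c$ small and $C$ large. The constant in $L$ is chosen last. Note that $\eta\ge1/n$ and $T\ge10nA/\sigma$.

\subsection{Predictors and directions}

A \emph{predictor} is a conditional density $q(y\mid x)$ with $1/n\le q\le M$. Its excess loss under the parameter $\theta$ is
\[
 \ell_\theta(q)=\E_\theta\ln\frac{p(y\mid x^\T\theta)}{q(y\mid x)}\ge0 .
\]
Any conditional density $q\le M$ gives a predictor $q^\flat=(1-1/n)q+1/n$, and $\ln q^\flat\ge\ln q-2/n$. For a unit vector $w$ and an angle $\phi$, let
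\[
 p_{w,\phi}(y\mid x)=\E_{z\sim N(0,1)}\,p(y\mid w^\T x\cos\phi+z\sin\phi).
\]
If $\theta$ makes angle $\phi$ with $w$, this is the density of $y$ given $w^\T x$, and its excess loss is $J(\sin^2\phi)$. Let $\Gamma$ be the set of multiples of $\sigma^2$ in $[0,\pi]$, and let $\calP(w)=\{p_{w,\phi}^\flat:\phi\in\Gamma\}$.

\begin{lemma}\label{lem:predict}
If $\|\theta-\theta'\|\le\sigma$, then $|\ell_\theta(q)-\ell_{\theta'}(q)|\le2A/n$ for every predictor $q$. Moreover, for all $\theta,w\in\sphere$,
\[
 J(\err(\theta,w))\le\min_{q\in\calP(w)}\ell_\theta(q)\le J(\err(\theta,w))+CA/n .
\]
\end{lemma}

\begin{proof}
Let $w$ bisect the angle $2\phi$ between $\theta$ and $\theta'$. The laws of $(x,y)$ under $\theta$ and $\theta'$ both have divergence at most $J(\sigma)\le n^{-2}$ from the law given by $p_{w,\phi}$. By Pinsker's inequality, they are within total variation distance $2/n$ of each other. The range of $\ln q$ has length at most $A$, and $\E_\theta\ln p(y\mid x^\T\theta)$ does not depend on $\theta$. This proves the first claim.

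In the display, the left inequality holds because $q$ depends on $x$ only through $w^\T x$. For the right one, move $\theta$ by at most $\sigma^2$ so that its angle with $w$ lies in $\Gamma$. Then use the first claim and the subadditivity of $J$.
\end{proof}

The converse relies on Gaussian hypercontractivity \citep{nelson}: if $z,z'$ are jointly normal and standard, with correlation in $[-\eta,\eta]$, then $\E r(z)r(z')\le\|r\|_{1+\eta}^2$ for every $r\ge0$.

\begin{lemma}\label{lem:list}
For every predictor $q$ there is a set $\calL(q)$ of at most $\exp(CA^2/\eta^2)$ unit vectors such that, for all $\theta\in\sphere$,
\[
 \ell_\theta(q)\ge(1-6\eta)\min_{w\in\calL(q)}J(\err(\theta,w))-CA/n .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: nearly orthogonal families.}
Fix a unit vector $w$ and an angle $\phi$. Put $v=\sin^2\phi$ and $N=\lceil ne^A\rceil$. For a unit vector $\xi\perp w$, write $\theta(\xi)=w\cos\phi+\xi\sin\phi$. We claim that if $\xi_1,\dots,\xi_N$ have pairwise inner products in $[-\eta,\eta]$, then
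\begin{equation}\label{eq:star}
 \frac1N\sum_{i=1}^N\ell_{\theta(\xi_i)}(q)\ge(1-6\eta)J(v)-2A/n .
\end{equation}
Let $P_i$ be the law of $(x,y)$ under $\theta(\xi_i)$, let $\bar P$ be the average of these laws, and let $P_0$ be the law given by $p_0=p_{w,\phi}$. The left side of \eqref{eq:star} is at least
\[
 \frac1N\sum_i\KL(P_i\|\bar P)=J(v)-\KL(\bar P\|P_0).
\]
All these laws give $\omega=(w^\T x,y)$ the same distribution. Given $\omega$, the part of $x$ orthogonal to $w$ is standard normal under $P_0$. Under $P_i$ it has relative density $r_\omega(\xi_i^\T x)$, where
\[
 r_\omega(z)=p(y\mid w^\T x\cos\phi+z\sin\phi)/p_0(y\mid x).
\]
The numbers $\kappa_\omega=\E_z[r_\omega\ln r_\omega]$ have mean $J(v)$.

Suppose $p_0(y\mid x)\ge1/n$, so that $r_\omega\le e^A$. Lemma~\ref{lem:mgf}, applied to $\ln r_\omega$ under the density $r_\omega$, gives $\E_zr_\omega^{1+\eta}\le1+3\eta\kappa_\omega$. By Jensen's inequality and hypercontractivity, the conditional divergence of $\bar P$ from $P_0$ is at most
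\[
 \ln\E_{P_0}\Bigl[\Bigl(\frac1N\sum_ir_\omega(\xi_i^\T x)\Bigr)^2\Bigm|\omega\Bigr]
 \le\ln\Bigl(\frac{e^A}N+\|r_\omega\|_{1+\eta}^2\Bigr)\le\frac1n+6\eta\kappa_\omega .
\]
If $p_0(y\mid x)<1/n$, the conditional divergence is at most $\ln(M/p_0)$. Such $\omega$ contribute at most $A/n$ in total, because $p_0\ln(M/p_0)\le A/n$ there. This proves \eqref{eq:star}.

\emph{Step 2: a tree of directions.}
Call $\xi$ \emph{good} for $(w,\phi)$ if $\ell_{\theta(\xi)}(q)$ is less than the right side of \eqref{eq:star}. Choose a maximal family of good vectors whose pairwise inner products are less than $\eta$ in absolute value.\footnote{The good set is open: the argument for Lemma~\ref{lem:predict} shows that $\ell_\theta(q)$ is continuous in $\theta$. A greedy choice along a fixed dense sequence therefore gives a maximal family that depends measurably on $q$.} By Step 1 it has fewer than $N$ members. The \emph{children} of $w$ are the normalizations of
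\[
 w\cos\phi\pm\eta\,\xi'\sin\phi,
\]
over all $\phi\in\Gamma$ and all $\xi'$ in the family for $(w,\phi)$. Each $w$ has at most $e^{CA}$ children. Start from any unit vector, and let $\calL(q)$ consist of it and its descendants down to depth $\lceil2A/\eta^2\rceil$. This set has the stated size.

Fix $\theta$ and a node $w$, and let $\rho$ be the distance from $\theta$ to the line spanned by $w$. Choose $\phi\in\Gamma$ and $\xi$ with $\|\theta-\theta(\xi)\|\le\sigma^2$. If $\xi$ is not good, then Lemma~\ref{lem:predict} gives the desired inequality at $w$. If $\xi$ is good, then $|\xi^\T\xi'|\ge\eta$ for some $\xi'$ in the family. So $\|\xi\mp\eta\xi'\|^2\le1-\eta^2$ for one choice of sign, and the line spanned by the corresponding child is within $(1-\eta^2/2)\rho+2\sigma^2$ of $\theta$.

Descend the tree in this way. Either the first case occurs, or we reach a leaf with $\rho\le e^{-A}+4\sigma^2/\eta^2\le5\sigma$. At such a leaf $J(\rho^2)\le C/n^2$, and the inequality follows from $\ell_\theta(q)\ge0$.
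\end{proof}

\subsection{Combining the two experiments}

Realize the Gaussian observations as the unit increments of $Y_t=t\truth+B_t$, where $B$ is a standard Brownian motion in $\mathbb R^d$. Let $\calF_{j,t}$ be generated by the first $j$ labeled samples, the path of $Y$ up to time $t$, and an independent random seed. Let $\iota(j,t)$ be the logarithm of the posterior density given $\calF_{j,t}$, relative to $\Pi$, at $\truth$. Thus $\iota(0,t)=\iota_t$. A \emph{node} is a pair of integers $(j,t)\in[0,2n]\times[0,T]$.

The next lemma, proved in Appendix~\ref{app:rates}, shows that one number controls the growth of $\iota$ in both directions.

\begin{lemma}\label{lem:rates}
For each node there is an $\calF_{j,t}$-measurable list $\calL(j,t)$ of at most $e^\Lambda$ points of $\mathbb R^d$, containing $0$, with the following property. Put $V=V(j,t)=\min_{m\in\calL(j,t)}\|\truth-m\|^2$. With probability at least $1-1/(2n)$, for all nodes $(j,t)$ and all integers $j',t'$ in the ranges shown,
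\begin{align}
 \iota(j',t)&\le\iota(j,t)-\gamma^{-1}(j-j')J(V)+\Lambda &&(0\le j'<j),\label{eq:left}\\
 \iota(j',t)&\le\iota(j,t)+\gamma(j'-j)J(V)+\Lambda &&(j<j'\le2n),\label{eq:right}\\
 \iota(j,t')&\le\iota(j,t)-\gamma^{-1}(t-t')V/2+\Lambda &&(0\le t'<t),\label{eq:down}\\
 \iota(j,t')&\le\iota(j,t)+\gamma(t'-t)V/2+\Lambda &&(t<t'<\infty).\label{eq:up}
\end{align}
Each list can be required to contain any $\exp(A^2/\eta^2)$ prescribed $\calF_{j,t}$-measurable points.
\end{lemma}

These inequalities determine $\iota(s,0)$ from the values $\iota(0,t)$. The argument is deterministic and is given in Appendix~\ref{app:hopf}.

\begin{lemma}\label{lem:hopf}
Let $\delta_0=\delta^2/100$ and $L_0=CA\Lambda/\eta^2$. On the event of Lemma~\ref{lem:rates}, for all integers $0\le s\le2n$,
\[
 F((1-\delta_0)s)-L_0\le\iota(s,0)\le F((1+\delta_0)s)+L_0 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
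The definition of $F$ gives, for $s<s'$,
\begin{equation}\label{eq:slope}
 (s'-s)J(v_{s'})\le F(s')-F(s)\le(s'-s)J(v_s).
\end{equation}
In particular, $J(v_s)$ is nonincreasing in $s$. Let $b=\lfloor\delta n/4\rfloor$. Then $3\delta_0n\le\delta b/4$ and $L_0/b\le CA^7/(\delta^9n)$.

For (b), include in $\calL(n,0)$ the points $\rho\hat\theta$, for all multiples $\rho$ of $\sigma$ in $[-1,1]$. Then $V(n,0)\le\err(\truth,\hat\theta)+\sigma^2$. By \eqref{eq:right}, Lemma~\ref{lem:hopf} and \eqref{eq:slope},
\[
 \gamma bJ(V(n,0))+\Lambda\ge\iota(n+b,0)-\iota(n,0)\ge(1-\delta/4)\,bJ(v_{(1+\delta)n})-2L_0 .
\]
Dividing by $\gamma b$ proves (b).

For (a), let $V=V(n-b,0)$. The same argument with \eqref{eq:left} gives
\begin{equation}\label{eq:Vsmall}
 \gamma^{-1}bJ(V)-\Lambda\le\iota(n-b,0)-\iota(n-2b,0)\le(1+\delta/4)\,bJ(v_{(1-\delta)n})+2L_0 .
\end{equation}
Collect the predictors $\calP(m/\|m\|)$ for $m\in\calL(n-b,0)$, using any direction for $m=0$. They depend only on the first $n-b$ samples. By Lemma~\ref{lem:predict}, one of them has excess loss at most $J(V)+CA/n$. Let $\hat q$ be the one with the largest likelihood on the last $b$ samples, and let $\hat\theta$ be its direction. Lemma~\ref{lem:mgf} and a union bound give, with probability at least $1-1/(2n)$,
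\[
 J(\err(\truth,\hat\theta))\le\ell_{\truth}(\hat q)\le\gamma J(V)+CA\Lambda/(\eta b).
\]
Together with \eqref{eq:Vsmall}, this proves (a).

For a monotone binary response, choose the sign of $\hat\theta$ so that the log-odds $a(x)$ of $\hat q$ is nondecreasing in $\hat\theta^\T x$. Suppose $\hat\theta^\T\truth\le0$. Then $\Pr(y=1\mid\hat\theta^\T x)$ is nonincreasing, so $a(x)$ and $1\{y=1\}$ have nonpositive covariance. With Jensen's inequality, this gives
\[
 \E[\ln(1+e^a)-1\{y=1\}a]\ge\ln(1+e^{\E a})-\Pr(y=1)\E a\ge h(\Pr(y=1)).
\]
That is, $\ell_{\truth}(\hat q)\ge J(1)$. Hence $\ell_{\truth}(\hat q)\ge J(\err_+(\truth,\hat\theta))$ in all cases, and (a) holds for $\err_+$. So does (b), since $\err_+\ge\err$.
\end{proof}

In applications we use the following link between $R$ and the Gaussian estimation error.

\begin{lemma}\label{lem:R}
On the event of Lemma~\ref{lem:rates}, the following hold for $0\le u<u'$ and integers $0\le t\le T$.
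\begin{enumerate}
\item[(a)] If $V(0,t)\le u/\gamma$, then $R(u)\le R(u')+t(u'-u)/2+\Lambda$.
\item[(b)] If $V(0,t)\ge\gamma u'$, then $R(u)\ge R(u')+t(u'-u)/2-\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), by \eqref{eq:up}, restricting the supremum defining $R(u)$ to times $t'\le t$ lowers it by at most $\Lambda$. In case (b), by \eqref{eq:down}, the same is true for $R(u')$ and times $t'\ge t$. Now use $\iota_{t'}-t'u/2=(\iota_{t'}-t'u'/2)+t'(u'-u)/2$.
\end{proof}

\section{Lower bounds on the sample complexity}

\subsection{Arbitrary sets}

We keep the general response model of Section~\ref{sec:main}. Applying the next theorem at each level $u\ge v$ gives the left side of \eqref{eq:sandwich}.

\begin{theorem}\label{thm:genlower}
Let $n\ge L$ and $v\in(0,1)$, and suppose $t^\star(K,v)\ge2(1+\delta)nJ(v)/v$. For every estimator based on $n$ samples, there is $\truth\in K$ such that, with probability at least $1/3$,
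\[
 J(\err(\truth,\hat\theta))\ge(1-\delta)J(v)-L/n .
\]
\end{theorem}

\begin{proof}
We may assume $nJ(v)\ge L$, and hence $v>\sigma$. Let
\[
 t=\lfloor(2+\delta)nJ(v)/v\rfloor\le T,\qquad\Delta=\lfloor\delta nJ(v)/(2v)\rfloor .
\]
Since $t+\Delta<t^\star(K,v)$, the minimax theorem gives a prior on $K$ under which every estimator based on $t+\Delta$ Gaussian observations has squared error above $v$ with probability at least $1/2$. (Estimates may be projected onto the unit ball.)

Consider the point of $\calL(0,t)$ nearest to the mean $\truth+g/\sqrt\Delta$ of the last $\Delta$ observations. With probability at least $1-1/(2n)$, every $m$ in the list has $|g^\T(\truth-m)|\le C\sqrt\Lambda\,\|\truth-m\|$. The selected point then has squared error at most
\[
 \gamma V(0,t)+C\Lambda/(\eta\Delta)\le\gamma V(0,t)+\eta v .
\]
So, with probability at least $1/2-1/n$, the event of Lemma~\ref{lem:rates} holds and $V(0,t)\ge v/\gamma^2$.

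On this event, put $u=v/\gamma^3$ and $s=(1+\delta/4)n$. If $v_s<u$, then Lemma~\ref{lem:R}(b), the optimality of $v_s$, and concavity give
\[
 t(u-v_s)/2-\Lambda\le R(v_s)-R(u)\le s(J(u)-J(v_s))\le s(1-v_s/u)J(u).
\]
Since $tu/2-sJ(u)\ge\delta nJ(v)/8$, we get $1-v_s/u\le8\Lambda/(\delta nJ(v))$. Thus $J(v_s)\ge\gamma^{-3}J(v)-8\Lambda/(\delta n)$, which also holds if $v_s\ge u$. Now apply Theorem~\ref{thm:main}(b) with $\delta/4$.
\end{proof}

\subsection{Sparse vectors}

Let $K_k$ be the set of unit vectors with at most $k$ nonzero coordinates. Put $H=k\ln(d/k)$ and $v=\epsilon^2-\epsilon^4/4$. We consider any sequence of logistic models along which
\begin{equation}\label{eq:sparse}
 k\to\infty,\qquad\frac{\ln(d/k)}{\ln(2/\epsilon)}\to\infty,\qquad\frac{H}{\ln^{10}\bigl(2/(\epsilon\min\{\beta,1\})\bigr)}\to\infty .
\end{equation}
For fixed $\delta$ and $n\asymp H/J(v)$, Lemma~\ref{lem:logistic} then gives $L=o(H)$.

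\begin{theorem}\label{thm:sparselower}
Under \eqref{eq:sparse}, $n^\star(K_k,\beta,\epsilon)\ge(1-o(1))H/J(v)$.
\end{theorem}

The Gaussian calculation below is an instance of the all-or-nothing phenomenon for sparse priors \citep{nwz}.

\begin{proof}
Fix a small $\delta$. Since $v\le3/4$, Lemma~\ref{lem:logistic} gives $u<1$ with $J(u)=(1+3\delta)J(v)$. Take $\truth=\sqrt{1-u}\,e_1+\sqrt u\,\xi$, where $\xi$ is the normalized indicator of a uniform $(k-1)$-subset $S$ of $\{2,\dots,d\}$. Let $H'=(k-1)\ln(d/k)$. An independent copy $\xi'$ satisfies $\Pr(\xi^\T\xi'=\rho)\le2^ke^{-\rho H'}$.

Let $t=\lceil2H'/u\rceil$, and write $Y_t=t\truth+\sqrt t\,g$. Then
\[
 e^{-\iota_t}=\E_{\xi'}\exp\bigl(\sqrt{tu}\,g^\T(\xi'-\xi)-tu(1-\xi^\T\xi')\bigr).
\]
Integrating over the coordinates of $g$ outside $S$ gives
\[
 \E[e^{-\iota_t}\mid S,g_S]\le e^{\sqrt{tu}\|g_S\|}\sum_\rho2^ke^{-\rho H'-(1-\rho)tu/2}\le k2^ke^{\sqrt{tu}\|g_S\|-H'} .
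\]
As $k=o(H)$, Markov's inequality gives $\iota_t\ge(1-o(1))H$ with probability tending to one. On that event, $R(u')\ge(1-u'/u)H-o(H)$ for all $u'\le u$. Also, Lemma~\ref{lem:gausslist} with the list $\{\sqrt{1-u}\,e_1\}$ gives $R((1+H^{-1/2})u)=o(H)$ with probability tending to one.

Let $n=\lfloor(1-6\delta)H/J(v)\rfloor$ and $s=(1+\delta)n$, so that $sJ(u)\le(1-\delta)H$. If $v_s\le u$, then
\[
 (v_s/u)\,sJ(u)+(1-v_s/u)H-o(H)\le F(s)\le sJ(u)+o(H).
\]
Therefore $v_s\ge(1-o(1))u$. By Theorem~\ref{thm:main}(b), every estimator has $J(\err)>J(v)$ with probability tending to one. Finally, let $\delta\to0$.
\end{proof}

\subsection{Ellipsoids at zero temperature}

Fix $\alpha,Q>0$. Let $\beta=\infty$ and $d\ge n$, and let
\[
 K_{\alpha,Q}=\Bigl\{(\theta_0,\dots,\theta_{d-1})\in\sphere:\sum_ii^{2\alpha}\theta_i^2\le Q\Bigr\}.
\]
We use the weights of \citet{pinsker}. Given $t$, let $N$ solve $\sum_{i\ge1}i^\alpha(N^\alpha-i^\alpha)_+=Qt$, and put $\lambda_i=(1-(i/N)^\alpha)_+$. As $t\to\infty$, Riemann sums show that $N$ has order $t^{1/(2\alpha+1)}$, and that
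\[
 \frac1t\sum_i\lambda_i\sim\psi(t):=\bigl((2\alpha+1)Q\bigr)^{\frac1{2\alpha+1}}\Bigl(\frac\alpha{(\alpha+1)t}\Bigr)^{\frac{2\alpha}{2\alpha+1}} .
\]
With $\epsilon_n$ from \eqref{eq:pinsker} and $t_n=c_0n/\epsilon_n$, we have $\psi(t_n)=\epsilon_n^2$. The quantity $t_n\epsilon_n^2\sim nJ(\epsilon_n^2)$ has order $n^{1/(\alpha+1)}$, so it dominates $L$ and $\Lambda$ for fixed $\delta$.

\begin{theorem}\label{thm:elllower}
For any sequence of estimators, there are $\truth\in K_{\alpha,Q}$ such that $\|\hat\theta-\truth\|\ge(1-o(1))\epsilon_n$ with probability tending to one.
\end{theorem}

\begin{proof}
Fix a small $\delta$, and take the $N$ that corresponds to $t_n$. Draw independent $\theta_i\sim N(0,(1-\delta)a_i)$ for $i\ge1$, where $a_i=((N/i)^\alpha-1)_+/t_n$. We have $\sum_ii^{2\alpha}a_i=Q$, while $\max_ii^{2\alpha}a_i\to0$ and $\sum_ia_i\to0$. So, with probability tending to one, $\sum_ii^{2\alpha}\theta_i^2\le Q$ and $\sum_{i\ge1}\theta_i^2\le1$. Condition on this event, and choose $\theta_0\ge0$ to obtain a unit vector. This is our prior.

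We first show that, with probability tending to one,
\begin{equation}\label{eq:Vlarge}
 V(0,t)>(1-3\delta)\epsilon_n^2t_n/t\qquad\text{for all integers }t\in[t_n,T].
\end{equation}
Ignore the conditioning and coordinate $0$ for the moment. After $t$ observations, the posterior is normal, and its covariance has eigenvalues at most $1/t$. Since $a_i/(1+t_na_i)=\lambda_i/t_n$, the trace is at least $(1-2\delta)\epsilon_n^2t_n/t$ for large $n$. By Anderson's inequality and the Chernoff bound for a weighted sum of squared normals, any ball with the squared radius in \eqref{eq:Vlarge} has posterior mass at most $\exp(-c\delta^2t_n\epsilon_n^2)$.

The conditioning multiplies probabilities by at most $2$. The sample mean of coordinate $0$ has density at most $1+\sqrt t$ times a fixed probability density, whatever $\theta_0\in[0,1]$ is, so observing it costs at most this further factor. A union bound over $t$ and over the $e^\Lambda$ points of each list proves \eqref{eq:Vlarge}.

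Let $s=(1+\delta)n$, and write $v_s=\rho^2\epsilon_n^2$ with $\rho\ge0$. Suppose $\rho\le1-\delta$. Put
\[
 u=(\rho+\delta)^2\epsilon_n^2,\qquad t=\Bigl\lceil\frac{(1+2\delta)t_n}{\rho+\delta/2}\Bigr\rceil\in[t_n,T].
\]
Since $J(u')\sim c_0\sqrt{u'}$ as $u'\to0$, the optimality of $v_s$ gives, for large $n$,
\[
 R(v_s)-R(u)\le s(J(u)-J(v_s))=(1+\delta+o(1))\,\delta t_n\epsilon_n^2<t(u-v_s)/2-\Lambda .
\]
Lemma~\ref{lem:R}(b) forces $V(0,t)<\gamma u$. Compare this with \eqref{eq:Vlarge}, using $(\rho+\delta)^2\le(\rho+\delta/2)(\rho+2\delta)$ and $\gamma\to1$. We obtain $\rho+2\delta\ge(1-3\delta)/(1+2\delta)-o(1)$. So in all cases $\rho\ge1-8\delta$, with probability tending to one. Theorem~\ref{thm:main}(b) now gives $\|\hat\theta-\truth\|\ge\sqrt{\err}\ge(1-10\delta)\epsilon_n$. Let $\delta\to0$ slowly.
\end{proof}

\section{Upper bounds on the sample complexity}

\subsection{Arbitrary sets}

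The right side of \eqref{eq:sandwich} also holds for the general response model.

\begin{theorem}\label{thm:genupper}
Let $n\ge L$ and $v\in(0,1)$, and suppose $t^\star(K,u)\le2(1-\delta)nJ'(u)$ for all $u\in[v,1)$. There is an estimator based on $n$ samples such that, for every $\truth\in K$, with probability at least $1-2/n$,
\[
 J(\err(\truth,\hat\theta))\le(1+\delta)J(v)+L/n .
\]
For monotone binary responses, the same holds with $\err_+$.
\end{theorem}

We first raise the success probability of a Gaussian estimator at almost no cost in observations. The tool is the reverse hypercontractive inequality of \citet{borell}, used much as in the strong converses of \citet{lvv}. It implies that if $g,g'$ are standard normal vectors with correlation $\rho\in[0,1-\eta]$, and $f_1,f_2$ take values in $[0,1]$, then $\E f_1(g)f_2(g')\ge(\E f_1\cdot\E f_2)^{1/\eta}$.

\begin{lemma}\label{lem:amplify}
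Let $\tau\ge1$. From $\lceil\gamma t^\star(K,u)\rceil$ Gaussian observations, one can form a list of at most $e^{C\tau/\eta}$ points that, for every $\truth\in K$, contains a point within $\sqrt u$ of $\truth$ with probability at least $1-2e^{-\tau}$.
\end{lemma}

\begin{proof}
Let $t=t^\star(K,u)$ and $t'=\lceil\gamma t\rceil$. If $t=0$, rerun the estimator independently. Otherwise, by sufficiency, the estimator is a randomized function of the sample mean. Add independent noise to the observed mean $\truth+g/\sqrt{t'}$ to simulate $\truth+g'/\sqrt t$. The correlation of $g$ and $g'$ is $\sqrt{t/t'}\le1-\eta$.

Let $f_2(g')$ be the success probability given $g'$, so $\E f_2\ge1/2$. Let $f_1$ indicate the event $\E[f_2(g')\mid g]<(2e^\tau)^{-1/\eta}$. The reverse inequality forces $\E f_1<e^{-\tau}$. Off this event, $\lceil\tau(2e^\tau)^{1/\eta}\rceil$ independent simulations all fail with probability at most $e^{-\tau}$.
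\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genupper}]
By the minimax theorem, it suffices to treat an arbitrary prior on $K$. We may assume $v\ge\sigma$. Let $u_i=\gamma^iv$ and $t_i=\lceil\gamma t^\star(K,u_i)\rceil$, noting that $t_i=0$ when $u_i\ge1$. There are at most $CA/\eta$ indices $i\ge0$ with $u_i\le2$, and each has $t_i\le T$. Include in $\calL(0,t_i)$ the list from Lemma~\ref{lem:amplify}, with $\tau=CA$. With probability at least $1-1/n$, the event of Lemma~\ref{lem:rates} holds and $V(0,t_i)\le u_i$ for all these $i$. Lemma~\ref{lem:R}(a), the hypothesis and concavity then give
\[
 R(u_{i+1})-R(u_{i+2})\le\gamma^3(1-\delta)n\bigl(J(u_i)-J(u_{i-1})\bigr)+2\Lambda .
\]
Let $s=(1-\delta/4)n$, and suppose $v_s>u_1$. Summing over the $i\ge0$ with $u_{i+1}<v_s$ gives
\[
 s\bigl(J(v_s)-J(\gamma v)\bigr)\le R(u_1)-R(v_s)\le(1-\delta/2)n\bigl(J(v_s)-J(v/\gamma)\bigr)+L_0 .
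\]
Rearranging yields $J(v_s)\le(1+C\eta/\delta)J(v)+4L_0/(\delta n)$. This also holds if $v_s\le u_1$. Now apply Theorem~\ref{thm:main}(a) with $\delta/4$.
\end{proof}

\subsection{Sparse vectors}

\begin{theorem}\label{thm:sparseupper}
Under \eqref{eq:sparse}, $n^\star(K_k,\beta,\epsilon)\le(1+o(1))H/J(v)$.
\end{theorem}

\begin{proof}
Fix a small $\delta$, and let $u=c\delta^2v$. By Lemma~\ref{lem:logistic}, $J(2u)\le\delta J(v)$. The set $K_k$ has a $\sqrt u$-cover of size at most $\binom dk(3/\sqrt u)^k\le e^{(1+o(1))H}$. Apply Lemma~\ref{lem:gausslist} to this cover. Uniformly over priors on $K_k$, with probability tending to one, $R(2u)\le(1+o(1))H$. Hence
\[
 sJ(v_s)\le F(s)\le\delta sJ(v)+(1+o(1))H .
\]
Take $n=\lceil(1+5\delta)H/J(v)\rceil$ and $s=(1-\delta)n$. Theorem~\ref{thm:main}(a) gives $J(\err_+)<J(v)$ with probability tending to one. Apply the minimax theorem, and let $\delta\to0$.
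\end{proof}

\subsection{Ellipsoids at zero temperature}

\begin{theorem}\label{thm:ellupper}
For $\beta=\infty$, there are estimators with $\|\hat\theta-\truth\|\le(1+o(1))\epsilon_n$ with probability tending to one, uniformly over $\truth\in K_{\alpha,Q}$.
\end{theorem}

\begin{proof}
Multiply coordinate $i$ of the mean of $t$ Gaussian observations by $\lambda_i$. The mean squared error is at most
\[
 QN^{-2\alpha}+\frac1t\sum_i\lambda_i^2=\frac1t\sum_i\lambda_i\sim\psi(t).
\]
The $\ell_2$ error is a $t^{-1/2}$-Lipschitz function of the standardized noise, so its variance is at most $1/t=o(\psi(t))$. Hence $t^\star(K_{\alpha,Q},u)\le(1+o(1))\psi^{-1}(u)$ as $u\to0$, uniformly in $d$. By Lemma~\ref{lem:logistic}, as $v\to0$,
\[
 \sup_{v\le u<1}\frac{t^\star(K_{\alpha,Q},u)}{2J'(u)}\le(1+o(1))\frac{\sqrt v\,\psi^{-1}(v)}{c_0} .
\]
At $v=(1+\delta)\epsilon_n^2$, the right side is at most $(1-\delta/4)n$ for large $n$. Apply Theorem~\ref{thm:genupper} with $\delta/4$, use $J(u)\sim c_0\sqrt u$, and let $\delta\to0$ slowly.
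\end{proof}

\section{Discussion}

Under normal design, the sample complexity depends on the response model only through $J$, and on the parameter set only through Gaussian mean estimation. Our estimators use knowledge of both, and they are not computationally efficient. We have not optimized $L$, and the results say nothing when $nJ(v)$ is smaller than $L$. For sparse vectors at zero temperature, the optimal sample size is half of the right side of \eqref{eq:sandwich}. We do not know whether a polynomial-time estimator can gain this factor of two. Another open direction is to treat responses that depend on several linear forms, as in softmax regression, where the error $v$ becomes a matrix.

\appendix

\section{Bounds on the information function}

The concavity in the next lemma appears, under regularity conditions, in \citet{bkmmz}.

\begin{lemma}\label{lem:J}
The function $J$ is continuous, nondecreasing and concave, with $J(0)=0$ and $J(1)\le\ln M$.
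\end{lemma}

\begin{proof}
Let $W$ be a scalar Brownian motion, draw $y$ from $p(\cdot\mid W_1)$, and put $\Psi(r)=I(W_r;y)$. Then $J(v)=\Psi(1)-\Psi(1-v)$. The function $\Psi$ is nondecreasing by data processing, and $\Psi(1)\le\ln M$.

Split $W_1$ into $N$ i.i.d.\ increments $X_i$. Then $\Psi(i/N)=I(X_1,\dots,X_i;y)$, so
\[
 \Psi((i+1)/N)-\Psi(i/N)=I(X_{i+1};y,X_1,\dots,X_i).
\]
By exchangeability, this is nondecreasing in $i$. So $\Psi$ is convex on the rationals, and hence on $[0,1]$ by monotonicity. It is therefore continuous on $[0,1)$. Continuity at $1$ follows from the bounded convergence of the martingale $\E[p(y\mid W_1)\mid W_r]$, for each fixed $y$.
\end{proof}

\begin{lemma}\label{lem:logistic}
In the logistic model, uniformly over $\beta\in(0,\infty]$ and $v\in(0,1)$,
\[
 J'(v)\asymp J(v)/v\asymp\min\{\beta^2,\beta,v^{-1/2}\}.
\]
In particular, $J(v)\le C\sqrt v$, and $J(u)\le C\sqrt{u/v}\,J(v)$ for $u\le v$. If $\beta^2v\to0$, then $J(v)\sim vJ'(v)$. If $\beta=\infty$ and $v\to0$, then $J(v)\sim c_0\sqrt v$ and $2J'(v)\sim c_0/\sqrt v$.
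\end{lemma}

\begin{proof}
Let $z$ be standard normal, and let $f_v(a)=\E f(a+\sqrt v\,z)$. This is the distribution function of $\zeta/\beta+\sqrt v\,z$, where $\zeta$ is an independent standard logistic variable. We have $J(v)=\E h(f_v(W_{1-v}))-\E h(f(z))$. It\^o's formula for the martingale $f_{1-r}(W_r)$ gives
\[
 2J'(v)=\E\frac{f_v'(a)^2}{f_v(a)(1-f_v(a))},\qquad a\sim N(0,1-v).
\]
The integrand is jointly convex in $(f_v',f_v)$. Jensen's inequality over $z$ bounds the expectation by $\beta^2\E[f(z)(1-f(z))]\le\min\{\beta^2,\beta\}$. Jensen's inequality over $\zeta$ bounds it by $C/\sqrt v$ for $v\le1/2$, because $\Phi'^2/(\Phi(1-\Phi))$ is integrable. Concavity extends this bound to $v>1/2$.

For the lower bound, use $J'(v)\ge2\E f_v'(a)^2$. The mean of $f_v'(a)$ is the density of $z+\zeta/\beta$ at zero, which is at least $c\min\{\beta,1\}$. This suffices unless $\beta\ge4$ and $v\le1/16$. In that case, put $s=1/\beta+\sqrt v\le1/2$. Chebyshev's inequality gives $\int_{-4s}^{4s}f_v'\ge3/4$, and Cauchy--Schwarz then gives $\E f_v'(a)^2\ge c/s$. The bounds on $J$ follow by integration.

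The logarithms of $f'$, $f$ and $1-f$ are $\beta$-Lipschitz. So if $\beta^2v\to0$, smoothing changes each of these functions by a uniform factor $1+o(1)$. It follows that $2J'(u)\sim\beta^2\E[f(z)(1-f(z))]$ uniformly over $u\le v$, and hence $J(v)\sim vJ'(v)$.

For $\beta=\infty$, we have $J(v)=\E h(\Phi(z\sqrt{(1-v)/v}))\sim c_0\sqrt v$ by a change of variables. Concavity allows this asymptotic relation to be differentiated.
\end{proof}

\section{Proof of Lemma~\ref{lem:rates}}\label{app:rates}

We begin with two deviation bounds of a standard type.

\begin{lemma}\label{lem:mgf}
Suppose $A\ge2$, $Z\le A$ and $\E e^{-Z}\le1$. Then for $|\lambda|\le1/A$,
\[
 \E e^{\lambda Z}\le1+(\lambda+2A\lambda^2)\E Z .
\]
Consequently, let $q_i$ be predictors, each determined by the samples before the $i$th and by data independent of the samples given $\truth$. For any fixed range of indices, with probability at least $1-2e^{-\tau}$,
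\[
 \Bigl|\sum_i\ln\frac{p(y_i\mid x_i^\T\truth)}{q_i(y_i\mid x_i)}-\sum_i\ell_{\truth}(q_i)\Bigr|\le\eta\sum_i\ell_{\truth}(q_i)+\frac{2A\tau}\eta .
\]
\end{lemma}

\begin{proof}
Let $\chi(z)=e^{-z}-1+z$, so that $\E\chi(Z)\le\E Z$. For $z<0$, comparing power series gives $e^{\lambda z}-1-\lambda z\le\lambda^2\chi(z)$. For $0\le z\le A$, the left side is at most $\lambda^2z^2\le2A\lambda^2\chi(z)$, since $\chi(z)\ge z^2/(2+z)$. This proves the first claim. For the second, condition on $\truth$, and apply Markov's inequality to the resulting exponential supermartingales with $\lambda=\pm\eta/(2A)$.
\end{proof}

\begin{lemma}\label{lem:gausslist}
Let $\calL$ be a finite $\calF_{j,t}$-measurable list, let $V=\min_{m\in\calL}\|\truth-m\|^2$, and let $\lambda\in(0,1]$. With probability at least $1-2e^{-\tau}$, for all $t'\ge t$,
\[
 \iota(j,t')-\iota(j,t)\le(1+\lambda)(t'-t)V/2+\ln|\calL|+2\tau/\lambda .
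\]
\end{lemma}

\begin{proof}
Let $D_m=\exp(m^\T(Y_{t'}-Y_t)-(t'-t)\|m\|^2/2)$, and let $\bar D$ be the average of $D_\theta$ under the posterior given $\calF_{j,t}$. The left side equals $\ln(D_{\truth}/\bar D)$. In the filtration of the observations, $|\calL|^{-1}\sum_{m\in\calL}D_m/\bar D$ is a nonnegative martingale with mean one. By Ville's inequality, it stays below $e^\tau$ with probability at least $1-e^{-\tau}$. For the point $m\in\calL$ nearest to $\truth$,
\[
 \ln(D_{\truth}/D_m)=(t'-t)V/2+(\truth-m)^\T(B_{t'}-B_t).
\]
By Ville's inequality again, the last term stays below $\lambda(t'-t)V/2+\tau/\lambda$ with probability at least $1-e^{-\tau}$. Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rates}]
Let $q_{i,t}(y\mid x)$ be the posterior average of $p(y\mid x^\T\theta)$ given $\calF_{i-1,t}$. Let $m_{j,r}=\E[\truth\mid\calF_{j,r}]$. The list $\calL(j,t)$ consists of $0$, the prescribed points, and
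\begin{itemize}
\item the points $\rho w$, where $w\in\calL(q_{i,t}^\flat)$ for some $i\le j$, and $\rho\in[-1,1]$ is a multiple of $\sigma$;
\item the averages $(t-t')^{-1}\int_{t'}^tm_{j,r}\,dr$, for integers $0\le t'<t$.
\end{itemize}
Its size is at most $\exp(CA^2/\eta^2)$. We use $e^{O(A)}$ deviation bounds below, so a union bound with $\tau=CA$ covers all of them.

By Bayes' rule, for $j_1<j_2$,
\[
 \iota(j_2,t)-\iota(j_1,t)=\sum_{j_1<i\le j_2}\ln\frac{p(y_i\mid x_i^\T\truth)}{q_{i,t}(y_i\mid x_i)} .
\]
For \eqref{eq:left}, replace each $q_{i,t}$ by $q_{i,t}^\flat$, which raises the sum by at most $4$. Lemma~\ref{lem:list} gives $\ell_{\truth}(q_{i,t}^\flat)\ge(1-6\eta)J(V)-CA/n$ for every $i\le j$. Now apply Lemma~\ref{lem:mgf}.

For \eqref{eq:right}, let $\calP$ be the union of the sets $\calP(m/\|m\|)$ over $m\in\calL(j,t)$. The variable
\[
 \frac1{|\calP|}\sum_{q\in\calP}\ \prod_{j<i\le j'}\frac{q(y_i\mid x_i)}{q_{i,t}(y_i\mid x_i)}
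\]
has mean at most one. So, with probability at least $1-e^{-\tau}$, every $q\in\calP$ satisfies
\[
 \iota(j',t)-\iota(j,t)\le\sum_{j<i\le j'}\ln\frac{p(y_i\mid x_i^\T\truth)}{q(y_i\mid x_i)}+\ln|\calP|+\tau .
\]
By Lemma~\ref{lem:predict}, some $q\in\calP$, determined by $\truth$ and $\calF_{j,t}$, has excess loss at most $J(V)+CA/n$. Apply Lemma~\ref{lem:mgf} to this $q$, conditionally on $\truth$ and $\calF_{j,t}$.

For \eqref{eq:down}, It\^o's formula gives
\[
 \iota(j,t)-\iota(j,t')=\frac12\int_{t'}^t\|\truth-m_{j,r}\|^2\,dr+\int_{t'}^t(\truth-m_{j,r})^\T dB_r .
\]
By the exponential martingale inequality, this is at least $\frac{1-\eta}2\int_{t'}^t\|\truth-m_{j,r}\|^2dr-\tau/\eta$ with probability at least $1-e^{-\tau}$. By Jensen's inequality, the integral is at least $(t-t')V$.

Finally, \eqref{eq:up} is Lemma~\ref{lem:gausslist} with $\lambda=\eta$.
\end{proof}

\section{Proof of Lemma~\ref{lem:hopf}}\label{app:hopf}

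\paragraph{A comparison function.}
Let $\tilde J(v)=J(v^{1-\eta})$ on $[0,1]$. This function is concave. Treating $v\ge\sigma^2$ and $v<\sigma^2$ separately gives
\begin{equation}\label{eq:Jtilde}
 J(v)\le\tilde J(v)\le e^{2\eta A}J(v)+n^{-2}.
\end{equation}
For $r,t\ge0$, define
\[
 G(r,t)=\max_{0\le v\le1}\{r\tilde J(v)-tv/2\}.
\]
Let $v(r,t)$ be a maximizer, with $v(r,0)=1$, and $v(0,t)=0$ for $t>0$. If $r,t>0$, the maximizer is positive, because $\tilde J$ has infinite slope at zero.

The reason for using $\tilde J$ is that this maximizer varies slowly. Suppose $v=v(r,t)<v'=v(r',t')$, with all four arguments positive. The function $u^\eta\tilde J'(u)=(1-\eta)J'(u^{1-\eta})$ is nonincreasing. The one-sided optimality conditions at $v$ and $v'$ therefore give $(v')^\eta t'/r'\le v^\eta t/r$. Thus, if $t/r$ changes by a factor of at most $e^{2\eta^2}$, the maximizer changes by a factor of at most $\gamma$.

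\paragraph{Paths.}
Fix $s$ and a number $\lambda\in[1/2,2]$. On nodes with $j\le s$, set
\[
 U(j,t)=\iota(j,t)+G(\lambda(s-j),t).
\]
A horizontal step changes $j$ by $b=\max\{1,\lfloor\eta^2(s-j)\rfloor\}$, shortened if needed to keep $j\ge0$. A vertical step changes $t$ by $\Delta=\max\{1,\lfloor\eta^2t\rfloor\}$. A path of nodes that is monotone in both coordinates has at most $CA/\eta^2$ steps. We build two such paths, on which each step raises $U$ by at most $2\Lambda$.

For a step of length one, this is immediate from \eqref{eq:left}--\eqref{eq:up}. For a longer step, let $v$ and $v'$ be the maximizers before and after it. Then $v/\gamma\le v'\le\gamma v$, also when $r=0$ or $t=0$. The change in $G$ satisfies
\[
 G(r',t')-G(r,t)\le(r'-r)\tilde J(v')-(t'-t)v'/2 .
\]
Below, $V$ denotes the value of $V(j,t)$ before the step.

\paragraph{Upper bound.}
Take $\lambda=\gamma^4$, start at any node $(0,t_0)$, and move as follows until $j=s$.
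\begin{itemize}
\item If $V>\gamma^2v$, decrease $t$. This cannot occur at $t=0$, since $V\le1$. By \eqref{eq:down}, $\iota$ changes by at most $-\gamma\Delta v/2+\Lambda$, while $G$ rises by at most $\gamma\Delta v/2$.
\item Otherwise, increase $j$. By \eqref{eq:right}, $\iota$ rises by at most $\gamma^3bJ(v)+\Lambda$, while $G$ falls by at least $\lambda bJ(v)/\gamma=\gamma^3bJ(v)$.
\end{itemize}
At the last node, $U=\iota(s,t)\ge\iota(s,0)-\Lambda$ by \eqref{eq:down}. Hence
\[
 \iota(s,0)\le\iota_{t_0}+G(\lambda s,t_0)+CA\Lambda/\eta^2 .
\]
Given $u\in[\sigma,1]$, let $t_1$ be $2\lambda s$ times the left derivative of $\tilde J$ at $u$. Then $u$ attains the maximum in $G(\lambda s,t_1)$, and $t_1\le8nA/\sigma$. Taking $t_0=\lceil t_1\rceil$ and using \eqref{eq:Jtilde} gives
\[
 \iota_{t_0}+G(\lambda s,t_0)\le R(u)+\lambda e^{2\eta A}sJ(u)+C .
\]
For $u>1$, the same bound holds with $t_0=0$, since $R\ge0$. For $u<\sigma$, it follows from the case $u=\sigma$, since $R$ is nonincreasing. Minimizing over $u$ and using $\lambda e^{2\eta A}\le1+\delta_0$ proves the upper bound.

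\paragraph{Lower bound.}
Take $\lambda=\gamma^{-4}e^{-2\eta A}$, start at $(s,0)$, and move as follows until $j=0$.
\begin{itemize}
\item If $V<v/\gamma^2$ and $v>\sigma$, increase $t$. Since $G\ge0$, the condition $v>\sigma$ implies $t\le4nA/\sigma$, so the step ends at a node. By \eqref{eq:up}, $\iota$ rises by at most $\Delta v/(2\gamma)+\Lambda$, while $G$ falls by at least $\Delta v/(2\gamma)$.
\item Otherwise, decrease $j$. By \eqref{eq:Jtilde}, $G$ rises by at most $\gamma^{-3}bJ(v)+1$. By \eqref{eq:left}, $\iota$ changes by at most $-\gamma^{-1}bJ(V)+\Lambda$. The total is at most $\Lambda+2$, because either $V\ge v/\gamma^2$ or $bJ(v)\le1$.
\end{itemize}
If the path ends at $(0,t)$, then
\[
 \iota(s,0)\ge\iota_t+G(\lambda s,t)-CA\Lambda/\eta^2 .
\]
Now let $V=V(0,t)$. Inequalities \eqref{eq:down} and \eqref{eq:up} give $R(\gamma V)\le\iota_t-tV/(2\gamma)+\Lambda$. Also, $G(\lambda s,t)\ge\lambda sJ(V/\gamma)-tV/(2\gamma)$. Therefore
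\[
 \iota_t+G(\lambda s,t)\ge R(\gamma V)+\lambda\gamma^{-2}sJ(\gamma V)-\Lambda\ge F((1-\delta_0)s)-\Lambda,
\]
where we used $\gamma V\le2$ and $\lambda\gamma^{-2}\ge1-\delta_0$. This proves the lower bound. \qed

\end{document}
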